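\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

\title{Non-statistical polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large degree we construct complex polynomials whose Julia set has positive area, and for which the empirical measures of almost every point of the Julia set diverge. They accumulate on all the invariant measures of a minimal attractor with exactly two ergodic measures. Such polynomials are dense in the closure of the strictly postcritically finite ones. In the construction, three critical points of high order of a return map create a drift toward small scales, and long near-parabolic passages change the time spent at each scale without destroying this drift.
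\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The statistics of an orbit of a continuous map $f$ are recorded by the empirical measures
\[
e_n(z)=\frac1n\sum_{i=0}^{n-1}\delta_{f^i(z)} .
\]
A map of a compact manifold is \emph{non-statistical} if these measures diverge on a set of positive volume. Takens \cite{Tk} asked how common this is. Near homoclinic tangencies it can be produced by local perturbations \cite{CV,KS}. In algebraic families other tools are needed. Hofbauer and Keller \cite{HK} found non-statistical quadratic maps of the interval, and Berger and Biebler \cite{BB} found non-statistical polynomial automorphisms of $\C^2$. Talebi \cite{Ta} gave the first examples among rational maps of the Riemann sphere. He proved that for a Baire generic map in the closure of the strictly postcritically finite rational maps, the empirical measures of almost every point accumulate on every invariant measure.

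The Julia set of these rational maps is the whole sphere, and the method does not extend to polynomials. Points of the Fatou set have convergent empirical measures, so a non-statistical polynomial needs a Julia set of positive area. But the area of the filled Julia set is upper semi-continuous, and it vanishes for strictly postcritically finite polynomials. Hence it vanishes generically in their closure.

Polynomial Julia sets of positive area were first constructed by Buff and Ch\'eritat \cite{BC}. Their Siegel and Cremer examples have uniquely ergodic attractors, by a theorem of Avila and Cheraghi \cite{AC}, and so do the Feigenbaum examples of Avila and Lyubich \cite{AL}. For these maps the empirical measures converge almost everywhere. To our knowledge the literature contains no complex polynomial which is non-statistical with respect to area. We show that such polynomials exist, and that they are found wherever Talebi's theorem suggests looking for them.

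\subsection*{Statement of the result}
We consider polynomials up to affine conjugacy. A polynomial is \emph{strictly postcritically finite} if each of its critical points in $\C$ is eventually mapped to a repelling cycle. As in \cite{Ta}, we call the closure of the set of these polynomials the \emph{maximal bifurcation locus}. It is the support of the bifurcation measure \cite{DF}.

\begin{maintheorem}
There is $d_0$ such that, in every degree $d\geq d_0$, the maximal bifurcation locus contains a dense set of polynomials $f$ with the following properties.
\begin{enumerate}
\item The Julia set $J(f)$ has positive area, and $f|_{J(f)}$ is ergodic with respect to area.
\item There is a minimal compact set $A$, carrying exactly two ergodic invariant probability measures, such that $\omega(z)=A$ for almost every $z\in J(f)$.
\item For almost every $z\in J(f)$, the accumulation points of $(e_n(z))_n$ are all the invariant probability measures on $A$.
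\end{enumerate}
In particular $f$ is non-statistical.
\end{maintheorem}

By the remark above, ``dense'' cannot be replaced by ``generic''. Our $d_0$ is very large and we do not estimate it. We prove nothing in small degree.

Positive area is obtained by an elementary mechanism which does not use \cite{BC} or \cite{AL}. We work with three critical points of the same large order, and with discs $D_0,D_1,D_2,\dots$ centered at them in cyclic order, so that $D_{j+3}\subset D_j$. Say that the points of $D_j\setminus D_{j+3}$ are at level $j$. We arrange that most of them are carried close to a repelling periodic point near $\partial D_{j+2}$, and spread evenly around it. Half of them fall inside $D_{j+2}$, at level $j+2$. The other half fall just outside, at level $j-1$. So the level behaves like a random walk with steps $+2$ and $-1$, which is transient. With one or two critical points the same scheme has no positive drift.

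The estimate behind this picture involves derivatives along the critical orbits, but not return times. We can therefore insert an arbitrarily long near-parabolic passage at each level. These passages give different statistics to two of the critical points, and a typical orbit imitates each of the two infinitely often.

Several ideas come from earlier work. Drift between scales at a critical point of high order was used by Bruin, Keller, Nowicki and van Strien \cite{BKNS} to find wild attractors on the interval. Nowicki and van Strien \cite{NS} proposed to obtain positive area in this way with one critical point, but Buff found a gap in their argument. Near-parabolic passages are used to control time averages in \cite{HK}, parabolic cycles play that role in \cite{Ta}, and minimal postcritical sets with several ergodic measures are known for interval maps \cite{Br}. The passage from existence to density follows McMullen's universality argument \cite{M2}.

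Section \ref{s:uni} collects estimates for maps close to $w^\ell+a$. In Section \ref{s:main} we reduce the Main Theorem to Propositions \ref{p:family} and \ref{p:triple}. The first is proved in Section \ref{s:family}. The second takes the rest of the paper: we build the levels in Section \ref{s:levels}, prove the area estimate in Section \ref{s:area}, and study empirical measures in Section \ref{s:stat}.

\section{Unicritical maps of large degree}\label{s:uni}

Throughout, $\ell$ is a large power of $2$ and $L=\log\ell$. Outside Section \ref{s:family}, the constants $C,c>0$ and those implicit in $O(\cdot)$ and $\asymp$ are absolute, and $o(1)$ tends to $0$ as $\ell\to\infty$, uniformly in all other data. We write $\ii=\sqrt{-1}$, so that $\ii^\ell=1$. We use Koebe's distortion and one-quarter theorems freely. Equations on parameters will be solved with the following standard consequence of the Schwarz lemma.

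\begin{lemma}\label{l:fix}
Let $h_\lambda$ be a holomorphic family of holomorphic self-maps of a polydisc, with values in a fixed compact subset. Then $h_\lambda$ has a unique fixed point. It is attracting and depends holomorphically on $\lambda$.
\end{lemma}

Let $\mathcal U$ be the set of univalent maps $\phi$ on $D(0,\ell^5)$ with $\phi'(0)=1$ and $|\phi(0)|<2$. They satisfy $\phi'=1+O(\ell^{-4})$ on $D(0,4\ell)$. For $\phi\in\mathcal U$ we regard
\[
F(w)=\phi(w^\ell)
\]
as a proper map of degree $\ell$ from $\Dom F=F^{-1}(D(0,\ell))\subset D(0,1.1)$ onto $D(0,\ell)$. Its critical value is $a=\phi(0)$. The \emph{depth} of a point $w$ is $t(w)=-\ell\log|w|$.

Fix the discs
\[
\Omega=D(-1,5/4)\subset\Delta=D(-1,7/4).
\]
Note that $\Omega$ contains $D(0,1/4)$ and $D(-2,1/4)$, that $\ii\in\Delta\setminus\overline\Omega$, and that $1\notin\overline\Delta$. If $|a-1|\le 2L/\ell$, then
\[
\gamma(w)=\ii\,\big(\phi^{-1}(w)\big)^{1/\ell},\qquad \arg\phi^{-1}(w)\in(0,2\pi),
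\]
is an inverse branch of $F$ from $\Delta$ into $D(\ii,C/\ell)$, and
\begin{equation}\label{e:gamma}
|\gamma'|=\frac{1+O(L/\ell)}{\sqrt2\,\ell}\quad\text{on }D(\ii,C/\ell).
\end{equation}
Its fixed point $p$ is repelling for $F$. Also $\ii p\in\Omega$ and $F(\ii p)=p$.

\begin{definition}
Let $N\geq2$. The map $F$ is \emph{$N$-slow} if $|a-1|\le2L/\ell$, the \emph{exit point} $x=F^N(0)$ is defined and lies in $D(-2,1/4)$, and $|(F^{N-1})'(a)|\le\ell^3$.
\end{definition}

The last bound does not depend on $N$. The next lemma is a form of parabolic implosion (see \cite{Sh}); we prove it in order to have uniformity in $\ell$.

\begin{lemma}\label{l:gate}
There is an infinite set $\mathcal N\subset\mathbb N$, depending only on $\ell$, with the following property. Let $\phi_{a,\lambda}\in\mathcal U$ depend holomorphically on $a\in D(0,2)$ and on $\lambda$ in a polydisc, with $\phi_{a,\lambda}(0)=a$. For each $N\in\mathcal N$ there is a holomorphic function $a(x,\lambda)$, $x\in D(-2,1/4)$, for which $\phi_{a,\lambda}(w^\ell)$ is $N$-slow with exit point $x$.
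\end{lemma}

\begin{proof}
Let $w_*=\ell^{-1/(\ell-1)}$. Write $w=w_*(1+2\eta/\ell)$ and $a=w_*(1+(2\alpha-1)/\ell)$ with $|\alpha|<1$. For bounded $\eta$, the map $F$ becomes $\alpha+G_0(\eta)+o(1)$, where $G_0(\eta)=\frac12(e^{2\eta}-1)$. An affine change of $\eta$, holomorphic in the parameters and $o(1)$-close to the identity, puts it in the form
\[
G(\eta)=\eta+\epsilon+\eta^2+O(\eta^3),\qquad \epsilon=\alpha+o(1).
\]
By Lemma \ref{l:fix} we may use $\epsilon\in D(0,1/2)$ as a parameter in place of $\alpha$. We take $\epsilon=(\pi/\tau)^2$, with $\tau\in D(2n,n/10)$ and $n\geq\ell$ an integer. Then $\alpha=o(1)$, so $|a-1|\le2L/\ell$. Fix a small absolute constant $\delta>0$.

\emph{Entrance.} The critical value is $-\frac12+o(1)$, and the $G_0$-orbit of $-\frac12$ increases to $0$. So after a fixed number $n'$ of steps the critical value reaches a point $u=-\delta'+o(1)$, where $0<\delta'<\delta$ is fixed.

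\emph{Exit.} We work in the coordinate $\eta$ before the affine change. One inverse branch of $F$ sends $x$ to $\frac12L+O(1)$. For $\operatorname{Re}\eta\geq0$ and $|\eta|\le L$, the principal inverse branch is $\frac12\log(1+2\eta)+o(1)$. The next preimage is thus $\frac12\log L+o(1)$. The map $\frac12\log(1+2\eta)$ contracts uniformly on $\operatorname{Re}\eta\geq\delta/4$, so the following preimages stay $o(1)$-close to one of its real orbits. After $n''=O(\log L)$ steps in all, with $n''$ depending only on $\ell$, we reach $v=\delta''+o(1)$ with $\delta''\in[\delta/2,\delta]$. The derivative of the iterate sending $v$ to $x$ is at most $C\ell\,(CL)^{n''}\le\ell^2$.

\emph{Passage.} The $\tau$-periodic function $\chi(Z)=-\frac\pi\tau\cot\frac{\pi Z}\tau$ satisfies $\chi'=\epsilon+\chi^2$. For $0<|Z|<1.5n$ we have $|\chi'|\asymp|Z|^{-2}$ and $\chi''/\chi'=2\chi=O(1/|Z|)$. Hence $G\circ\chi=\chi\circ\tilde G$ on $C<|Z|<1.4n$, where
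\[
\tilde G(Z)=Z+1+O(|Z|^{-1}),\qquad \tilde G'(Z)=1+O(|Z|^{-2}).
\]
Write $u=\chi(Z_u)$ and $v=\chi(Z_v)$, with $Z_u=1/\delta'+o(1)$ and $Z_v=-1/\delta''+o(1)$. As $\delta$ is small, the quantity $\tilde G^n(Z_u)-\tilde G^{-n}(Z_v)$ is defined, is holomorphic in $(\tau,x,\lambda)$, and lies in $D(2n,n/20)$. By Lemma \ref{l:fix} it equals $\tau$ for a holomorphic choice of $\tau=\tau(x,\lambda)$. Then $G^{2n}(u)=v$ and
\[
|(G^{2n})'(u)|\asymp|\chi'(Z_v)/\chi'(Z_u)|\asymp1 .
\]
This proves the lemma for $N=1+n'+2n+n''$.
\end{proof}

Let $F$ be $N$-slow. The critical values of $F^{N-1}$ lie in $D(0,1.1)$, so $F^{N-1}$ has an inverse branch $S$ on $D(-2,3/4)$ with $S(x)=a$. The power $(S(w))^\ell$ is univalent and does not vanish, which gives $|S'(x)|\le C/\ell$. Put
\[
\sigma=5-\log|S'(x)|\asymp L,\qquad H'=\{t(w)>\sigma\},\qquad H=\{t(w)>\sigma+1\}.
\]
These are discs centered at $0$, of radius $1-o(1)$. Since $2e^{-5}<1/64$,
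\begin{equation}\label{e:H}
F^N(H')\subset D(x,1/16).
\end{equation}
So every point of $H'$ has exactly $N$ iterates. In particular $H'$ contains none of the points $p,F(0),\dots,F^N(0)$.

\section{Proof of Main Theorem}\label{s:main}

Let $V=D(0,\ell)\times\mathbb Z/3\mathbb Z$. Its three components are called \emph{sheets}. A \emph{triple} is a map
\[
g(w,j)=(\varphi_j(w^\ell),\,j+1),\qquad \varphi_j\in\mathcal U,
\]
restricted to the preimage of $V$. Its critical points are $c_j=(0,j)$. A \emph{full family} is a holomorphic family of triples $g_b$, $b\in D(0,2)^3$, with $\varphi_j(0)=b_j$. The simplest one is $g_b(w,j)=(w^\ell+b_j,j+1)$.

The Main Theorem follows from two propositions, whose proofs are postponed.

\begin{proposition}\label{p:family}
Let $\ell=2^q$, and let $f_0$ be a strictly postcritically finite polynomial of degree $d>3q$. Every neighborhood of $f_0$ contains a holomorphic family $(f_b)_{b\in D(0,2)^3}$ for which there are a full family $(g_b)$ and conformal embeddings of $V$ in $\C$ such that:
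\begin{enumerate}
\item on each component of its domain $g_b$ is an iterate of $f_b$, and the intermediate images of that component avoid $V$;
\item each critical point of $f_b$ is eventually mapped to a critical value of $g_b$ or to a repelling cycle.
\end{enumerate}
\end{proposition}

For a triple $g$, let $A_g$ be the closure of the critical orbits. Let $X_g$ be the set of points whose orbit is defined for all times and accumulates on a critical point.

\begin{proposition}\label{p:triple}
If $\ell$ is large enough, every full family contains a triple $g$ such that:
\begin{enumerate}
\item $A_g$ is a minimal compact invariant set, and its invariant probability measures form a segment $[\mu_0,\mu_1]$ with $\mu_0\neq\mu_1$;
\item $X_g$ has positive area, and $g$ is ergodic on it;
\item for almost every $z\in X_g$, both $\mu_0$ and $\mu_1$ are accumulation points of $(e_n(z))_n$;
\item the critical points of $g$ are limits of repelling periodic points, and $g$ is a limit of members of the family whose critical points all land on repelling cycles.
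\end{enumerate}
\end{proposition}

We also use the following result; see \cite[Theorem 3.9]{M1}.

\begin{theorem*}[Lyubich, McMullen]
If the Julia set of a rational map is not the whole sphere, then the orbit of almost every point of the Julia set converges to the closure of the postcritical set.
\end{theorem*}

\begin{proof}[End of proof of Main Theorem]
Fix $\ell=2^q$ as in Proposition \ref{p:triple}, and let $d_0=3q+1$. Near a given strictly postcritically finite polynomial, take a family as in Proposition \ref{p:family}. Let $f$ be the member that corresponds to the triple $g$ of Proposition \ref{p:triple}. By item (4), $f$ lies in the maximal bifurcation locus and $c_j\in J(f)$. An orbit in the Fatou set can accumulate on $J(f)$ only at a parabolic cycle, and $c_j$ is not periodic. Hence $X_g\subset J(f)$, and $J(f)$ has positive area.

Let $A=\bigcup_nf^n(A_g)$. This is an infinite minimal compact set, and $A\cap V=A_g$. The closure of the postcritical set of $f$ in $\C$ is the union of $A$ and of a finite forward invariant set whose cycles are repelling. Only countably many orbits converge to the latter. So almost every $z\in J(f)$ converges to $A$, and $\omega(z)=A$ by minimality. The late visits of such a point to a small neighborhood of $A_g$ form an orbit of $g$, so some iterate of $z$ lies in $X_g$. Ergodicity follows.

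The map $f|_A$ is a tower over $g|_{A_g}$ with constant height on each sheet. Its invariant probability measures therefore form a nondegenerate segment. For almost every $z\in J(f)$, the accumulation set of $(e_n(z))_n$ lies in this segment and contains its endpoints. It is connected, because $e_{n+1}(z)-e_n(z)\to0$. So it is the whole segment.
\end{proof}

\section{Full families near strictly postcritically finite polynomials}\label{s:family}

In this section we prove Proposition \ref{p:family}. Here $\ell=2^q$ is fixed, and constants may depend on $f_0$.

Parametrize the monic centered polynomials with labelled critical points $\omega_1,\dots,\omega_{d-1}$ by $\lambda\in\C^{d-1}$, with $f_0$ at the origin. Choose $n\geq1$ such that each $f_0^n(\omega_i)$ is a repelling periodic point. Let $K_i$ be a linearizing coordinate on a small neighborhood of the continuation of this point, and let $\kappa_i$ be the inverse of its multiplier. Both are holomorphic in $\lambda$. Set
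\[
\Psi_i(\lambda)=K_i(f_\lambda^n(\omega_i)).
\]
The zeros of $\Psi=(\Psi_i)$ lie in an algebraic set on which all critical orbits are finite. That set is contained in the compact connectedness locus, so it is finite. Thus $\Psi$ is a finite germ.

\emph{Step 1: we may assume that the critical points of $f_0$ are simple and not postcritical, and that $D\Psi(0)$ is invertible.}
Let $Z$ be the proper analytic set where $D\Psi$ is singular, or where $f_\lambda^s(\omega_i)=\omega_j$ for some $0\le s\le n$ and $(s,i)\neq(0,j)$. Then $\Psi(Z)$ lies in the zero set of a nonzero germ $h$. Choose a repelling cycle of $f_0$ which is not postcritical. Let $y_i(\lambda)\ne0$ be the $K_i$-coordinate of one of its iterated preimages.

Fix rationally independent numbers $\alpha_i>0$. For small $\epsilon$ take integers $k_i$ with $|\kappa_i(0)|^{k_i}\asymp\epsilon^{\alpha_i}$, and put $t_i=\kappa_i(0)^{k_i}y_i(0)$. On the polydisc $\prod D(t_i,|t_i|/2)$ one monomial of $h$ dominates the sum of the others, so $h$ does not vanish. Hence $\Psi$ has an inverse branch on this polydisc, with values $O(\epsilon^c)$. As $k_i=O(\log(1/\epsilon))$, the ratios $\kappa_i(\lambda)^{k_i}y_i(\lambda)/t_i$ tend to $1$ there as $\epsilon\to0$. Lemma \ref{l:fix} gives a nondegenerate solution of
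\[
\Psi_i(\lambda)=\kappa_i(\lambda)^{k_i}y_i(\lambda),\qquad 1\le i\le d-1,
\]
outside $Z$. This polynomial is strictly postcritically finite and has the required properties. We rename it $f_0$, and use the components of its germ $\Psi$ as parameters.

\emph{Step 2: three critical points of order $\ell$.}
For $1\le i\le3q$, with indices taken modulo $3q$, choose an iterated preimage of $\omega_{i+1}$ in the domain of $K_i$. Now let $y_i(\lambda)$ denote its coordinate. The iterate sending it to $\omega_{i+1}$ is locally univalent, since $\omega_{i+1}$ is not postcritical. Fix a large $k$. By Lemma \ref{l:fix} we can impose
\[
\Psi_i=0\quad(i>3q),\qquad \Psi_i=\kappa_i^ky_i\quad(i\le3q,\ q\nmid i),
\]
leaving $\Psi_q,\Psi_{2q},\Psi_{3q}$ free near $0$. For $j=0,1,2$, the orbit of $c_j=\omega_{jq+1}$ then runs through $q$ simple critical points, ending with $\omega_i$, where $i=(j+1)q$. So in a suitable local coordinate $\zeta$ at $c_j$, an iterate of $f_\lambda$ followed by $K_i$ reads $\Psi_i+\zeta^\ell$.

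\emph{Step 3: closing the cycle.}
Follow this iterate by $k_*$ turns around the repelling cycle, and then by the passage to $c_{j+1}$. In the local coordinates at $c_j$ and $c_{j+1}$ we get
\[
\zeta\mapsto\psi_j\big(\kappa_i^{-k_*}(\Psi_i+\zeta^\ell)\big),
\]
where $\psi_j$ is univalent on a fixed neighborhood of $y_i$ and $\psi_j(y_i)=0$. For large $k_*$, Lemma \ref{l:fix} applied to $\Psi_i=\kappa_i^{k_*}\psi_j^{-1}(v_j)$ lets us use the three critical values $v_j$, in a fixed small disc, as parameters.

Put $\vartheta_j=\kappa_i^{-k_*}\psi_j'(\psi_j^{-1}(v_j))$. The cyclic system $s_{j+1}=\vartheta_js_j^\ell$ has nonvanishing holomorphic solutions, which tend to $0$ as $k_*\to\infty$. In the coordinates $w=\zeta/s_j$ our maps read $\varphi_j(w^\ell)$. Here $\varphi_j'(0)=1$, $\varphi_j(0)=v_j/s_{j+1}$, and $\varphi_j$ is univalent on a disc whose radius tends to infinity with $k_*$. Solving $v_j=s_{j+1}b_j$ by Lemma \ref{l:fix} gives a full family.

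The intermediate images of its domain are close to a fixed finite set of orbit points which contains no $c_j$, while the sheets shrink to the points $c_j$. This gives property (1), and (2) holds by construction. \qed

\section{Construction of the levels}\label{s:levels}

Fix a full family. A \emph{chart} is a coordinate $w$ on a sheet of the form $z=rw$, with $r\neq0$. All inverse branches below are inverse branches of iterates of $g$, written in charts. Fix integers $k\equiv1$ and $k'\equiv0\pmod 3$ with
\[
k=10\ell+O(1),\qquad k-k'=\ell\log 2/L+O(1).
\]

We first describe one return of a critical point. In the following lemma, $\gamma^k=\gamma^{k'}\circ\gamma^{k-k'}$ is a composition of $k$ inverse branches as in \eqref{e:gamma}, not necessarily equal.

\begin{lemma}\label{l:return}
Fix a chart $w$. Let $\Gamma$ be an inverse branch from $D(0,1/4)$ in this chart into the disc $\Omega$ in the domain of $\gamma^k$. Let $\Theta$ be univalent on $\Delta$, and suppose that a fixed iterate of $g$ sends $w$ to $w'$ whenever $w^\ell=\Theta(w')$. Assume that $\Phi=\Theta\circ\gamma^k\circ\Gamma$ vanishes at some $y\in D(0,1/8)$, and that $|\Theta'(\ii)|$ and $|\Gamma'(y)|$ lie in $[\ell^{-30},1]$. Define $\rho,\phi,T$ by
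\[
\rho^{\ell-1}=\Phi'(y),\qquad \phi(u)=\rho^{-1}\Phi^{-1}(\rho^\ell u),\qquad T=\rho^{-1}(\Theta\circ\gamma^{k'})^{1/\ell}.
\]
Then $|\rho|\asymp\ell^{-10}$, and $\phi$ is univalent on $D(0,\ell^5)$ with $\phi(0)=y/\rho$ and $\phi'(0)=1$. In the new chart $\tilde w=w/\rho$, an iterate of $g$ reads $\phi(\tilde w^\ell)$. For each choice of the root, $T$ is an inverse branch from $\Omega$ to the new chart, with $|T|=2+o(1)$ and $|T'|\asymp1/\ell$.
\end{lemma}

\begin{proof}
By \eqref{e:gamma}, $|\Phi'(y)|=(\sqrt2\ell)^{-k}\ell^{O(1)}$. Hence $|\rho|=(1+o(1))(\sqrt2\ell)^{-10}$. The image of $\Phi$ contains $D(0,|\Phi'(y)|/32)$, so $\phi$ is defined on $D(0,1/(32|\rho|))$. The other claims on $\phi$ follow from its definition.

The map $\Xi=\Theta\circ\gamma^{k'}$ is univalent on $\Delta$. It vanishes at a point $\ii+o(1)$, which is at a definite distance from $\Omega$. So on $\Omega$ we have $|\Xi|\asymp|\Xi'|=(\sqrt2\ell)^{-k'}\ell^{O(1)}$. Therefore
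\[
|T|=(1+o(1))(\sqrt2\ell)^{(k-k')/\ell}=2+o(1),\qquad |T'/T|=\ell^{-1}|\Xi'/\Xi|\asymp1/\ell.\qedhere
\]
\end{proof}

\begin{definition}
A triple \emph{has levels $0,\dots,J$} if we are given charts $z=r_jw$ on the sheets $j\bmod3$, for $-1\le j\le J$, with $r_{-1}=1$, such that the following holds for $0\le j\le J$.
\begin{enumerate}
\item[(L1)] In chart $j$, an iterate $g^{n_j}$ is an $N_j$-slow map $F_j(w)=\phi_j(w^\ell)$. We write $a_j$, $x_j$, $\gamma_j$, $p_j$, $S_j$, $\sigma_j$, $H_j$, $H'_j$ for the associated objects of Section \ref{s:uni}.
\item[(L2)] There is an inverse branch $T_j$ of an iterate $g^{m_j}$, from $\Omega$ in chart $j-1$ into $D(-2,1/100)$ in chart $j$. It satisfies $|T_j'|\geq\ell^{-12}$, and $|T_j'|\asymp1/\ell$ if $j\geq3$.
\item[(L3)] If $j\geq2$, the ratio $\rho_{j-3}=r_j/r_{j-3}$ satisfies $|\rho_{j-3}|\asymp\ell^{-10}$.
\item[(L4)] If $j+3\le J$, then $\rho_j,\phi_{j+3},T_{j+3}$ are given by Lemma \ref{l:return} in chart $j$, with $\gamma=\gamma_{j+2}$ and
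\[
\Theta_j(w)=\phi_j^{-1}\circ S_j\circ T_j(\rho_{j-1}w),\qquad \Gamma_j=T_{j+2}\circ T_{j+1}.
\]
\end{enumerate}
\end{definition}

Condition (L4) prescribes the orbit of $c_j$. It makes its slow passage under $F_j$ and exits to chart $j-1$. There it lands near $p_{j+2}$, where it stays for $k$ iterates of $F_{j+2}$. It then returns to chart $j$ through chart $j+1$. Thus
\begin{equation}\label{e:times}
\begin{aligned}
n_{j+3}&=N_jn_j+m_j+kn_{j+2}+m_{j+2}+m_{j+1},\\
m_{j+3}&=N_jn_j+m_j+k'n_{j+2}.
\end{aligned}
\end{equation}
We will have $n_j=k+2$ and $m_j=k'+2$ for $j\le2$. So $m_j\le n_j\le n_{j+1}$, and $n_{j+2}$ depends only on $N_0,\dots,N_{j-1}$.

Let $\Lambda_j$ be a copy of $D(-2,\frac1{16})\times D(-2,\frac18)\times D(-2,\frac14)$. It contains the compact set $\Lambda_j'=\overline D(-2,\frac1{100})\times\overline D(-2,\frac1{16})\times\overline D(-2,\frac18)$.

\begin{proposition}\label{p:levels}
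For any successive choices of $N_0,N_1,\ldots$ in $\mathcal N$, there are holomorphic maps $\Lambda_0\to D(0,2)^3$ and $\Lambda_{j+1}\to\Lambda'_j\subset\Lambda_j$ with the following property. The triple determined by a point of $\Lambda_j$ has levels $0,\dots,j+2$. They depend holomorphically on that point, and its coordinates are $(x_j,x_{j+1},x_{j+2})$. The family over $\Lambda_j$ depends only on $N_0,\dots,N_{j+2}$.
\end{proposition}

\begin{proof}
Every equation in this proof is solved by Lemma \ref{l:fix}.

\emph{The first three levels.} For $b\in D(1,2L/\ell)^3$, the map $g$ has the inverse branches $\gamma$ and $-\ii\gamma$ on the disc $\Delta$ of each sheet. Given $(y_j)\in D(0,1/8)^3$, with $y_j$ in sheet $j$, solve
\[
b_j=-\ii\gamma(\gamma^k(y_j)),\qquad j=0,1,2.
\]
The right sides lie in $D(1,C/\ell)$, and the sheets match because $k\equiv1\pmod3$. Apply Lemma \ref{l:return} on sheet $j$, with $\Theta=\varphi_j^{-1}\circ(-\ii\gamma)$ and $\Gamma=\mathrm{id}$. It gives $r_j=\rho$, a map $\phi_j$, and a branch $T$ defined on sheet $j-1$, all holomorphic in the parameters. Solve $y_j=r_ja_j$, so that the parameters become $(a_j)\in D(0,2)^3$.

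The map $T$ is holomorphic and has modulus $2+o(1)$. On $\Omega\times D(0,3/2)^3$ it is therefore $o(1)$-close to a constant, and we choose the root for which $T=-2+o(1)$. Put $T_j(w)=T(r_{j-1}w)$. Three applications of Lemma \ref{l:gate} replace $a_0,a_1,a_2$ by $x_0,x_1,x_2$.

\emph{From $\Lambda_j$ to $\Lambda_{j+1}$.} We keep $x_{j+1},x_{j+2}$ as parameters. For $y\in D(0,1/8)$, solve
\[
x_j=T_j\big(\rho_{j-1}\,\gamma_{j+2}^k(\Gamma_j(y))\big)
\]
for $x_j$; the right side lies in $D(-2,1/100)$. Then Lemma \ref{l:return} applies to the data in (L4), since $|\Theta_j'(\ii)|\geq c\ell^{-25}$ and $|\Gamma_j'|\geq\ell^{-24}$. Solve $y=\rho_ja_{j+3}$ for $y$, with $a_{j+3}\in D(0,2)$. Now restrict to
\[
|a_{j+3}|<3/2,\qquad x_{j+1}\in D(-2,1/16),\qquad x_{j+2}\in D(-2,1/8).
\]
As before, we can choose the root so that $T_{j+3}=-2+o(1)$ on this smaller polydisc. Finally Lemma \ref{l:gate} replaces $a_{j+3}$ by $x_{j+3}$.
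\end{proof}

\section{Most points reach the deep levels}\label{s:area}

Let $D_j$ be the open unit disc of chart $j$, and let $\mathcal D_J=D_J\cup D_{J+1}\cup D_{J+2}$. Put $\theta=4/5$, so that
\begin{equation}\label{e:theta}
\tfrac12(\theta^2+\theta^{-1})=0.945 .
\end{equation}

\begin{proposition}\label{p:area}
Let $g$ have levels $0,\dots,J+5$. Let $B$ be the set of points of $V$ whose orbit, as long as it is defined, does not meet $\mathcal D_J$. For $3\le j\le J$, the proportion of the area of $D_j$ occupied by $B$ is at most $C\theta^j$.
\end{proposition}

The constant depends neither on $J$ nor on the numbers $N_j$. The proof takes the rest of this section. We write $\dens Q$ for the proportion of $B$ in a set $Q$, and $\av_I$ for the average over an interval $I$. The set $B$ is forward invariant. So for any inverse branch $\psi$ on $D(z,2s)$,
\begin{equation}\label{e:transfer}
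\dens D\big(\psi(z),\tfrac14s|\psi'(z)|\big)\le C\dens D(z,s).
\end{equation}

Let $\beta_j(t)$ be the proportion of the circle of depth $t$ in chart $j$ which lies in $B$. Put $h_j=-\ell\log|\rho_j|$. Then $\beta_j(h_j+t)=\beta_{j+3}(t)$, and $\beta_j(t)=0$ for $t>0$ and $j\geq J$. Let $W=L^2$. Define $E$ and $M$ as the smallest numbers such that, for $0\le j<J$ and all intervals $I\subset[0,h_j]$,
\[
\av_I\beta_j\le E\theta^j\ \text{ if }|I|\geq W,\qquad
\av_I\beta_j\le M\theta^j\ \text{ if }|I|\geq 1 .
\]
Both are finite. We will prove that
\begin{equation}\label{e:two}
M\le C+CE+o(1)M,\qquad E\le C+0.95E+o(1)M .
\end{equation}
The levels $j<10$ are covered by the additive constants.

Call a disc $D(w,s)$ in a chart \emph{wide} if $s\geq W|w|/\ell$.

\begin{lemma}\label{l:discs}
Let $Q=D(w,s)\subset D(0,100)$ in chart $j\geq3$.
\begin{enumerate}
\item If $s=R|w|/\ell$ with $c\le R\le\ell/2$, then $\dens Q\le C\av_I\beta_j$, where $I=[t(w)-2R,t(w)+2R]$.
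\item If $Q$ is wide, then $\dens Q\le CE\theta^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $B$ is invariant under the rotation by $2\pi/\ell$. In (1), $Q$ lies in a polar rectangle of comparable area, with depths in $I$ and with angular width a multiple of $2\pi/\ell$. This proves (1). For (2), note that $\av_I\beta_j\le CE\theta^j$ for every $I\subset[-h_{j-3},\infty)$ of length at least $W$. If $s\le|w|/2$, apply (1). Otherwise $Q\subset D(0,3s)$, which is a union of annuli of width $W$ in depth.
\end{proof}

For large $\ell$ the inequalities \eqref{e:two} give $E\le C$. Since $D_j$ is wide, they imply Proposition \ref{p:area}.

\subsection{Following the critical orbit}
Fix $4\le j\le J+2$. Put $y=\rho_ja_{j+3}$ and $y_n=\gamma_{j+2}^n(\Gamma_j(y))$. By (L4), the orbit of $a_j$ passes through the following points $z_\nu$:
\[
\begin{array}{c|ccccccc}
\nu&0&1&2&3,\dots,k+3&k+4&k+5&k+6\\ \hline
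z_\nu&a_j&x_j&\rho_{j-1}y_k&y_k,\dots,y_0&T_{j+1}(y)&y&a_{j+3}\\
\text{chart}&j&j&j-1&j+2&j+1&j&j+3
\end{array}
\]
Each is the image of the next under, respectively, $S_j$, $T_j$, multiplication by $\rho_{j-1}$, $\gamma_{j+2}$ ($k$ times), $T_{j+2}$, $T_{j+1}$, and multiplication by $\rho_j$. Composing these maps gives inverse branches $\psi_\nu$ on $D(z_\nu,1/8)$ with $\psi_\nu(z_\nu)=a_j$.

Let $t_\nu=-\log|\psi_\nu'(z_\nu)|$. Then $t_1+5=\sigma_j$ and $t_{k+6}=h_j$. The gap $t_{\nu+1}-t_\nu$ is $10L+O(1)$ for $\nu\in\{2,k+5\}$, and $L+O(1)$ for all other $\nu\geq1$.

The map $F_j$ sends the depths $[t,t+1]$ into $D(a_j,2e^{-t})$. Together with \eqref{e:transfer}, this gives
\begin{equation}\label{e:station}
\av_{[t,t+1]}\beta_j\le C\dens Q_t,\qquad Q_t=D(z_\nu,8e^{t_\nu-t}),
\end{equation}
for $0\le t\le h_j$. Here $\nu=0$ if $t<\sigma_j$, and otherwise $\nu$ is defined by $t_\nu+5\le t<t_{\nu+1}+5$.

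For $\nu\in\{2,k+5\}$ we have $|z_\nu|\asymp e^{t_\nu-t_{\nu+1}}$, so $Q_t$ is wide. For the other $\nu\geq1$ we have $|z_\nu|\asymp1$. In that case the radius of $Q_t$ is at least $c/\ell$, and $Q_t$ is wide unless $|t-t_{\nu+1}|\le C\log W$.

Thus the $t\geq\sigma_j$ for which $Q_t$ is not wide lie in intervals of length $O(\log L)$. These intervals are at distance at least $L/2$ from each other, from $\sigma_j$, and from $h_j$. Using Lemma \ref{l:discs}(2) outside them, and the definition of $M$ on them, we obtain:

\begin{lemma}\label{l:ends}
Let $I\subset[\sigma_j,h_j]$ be an interval of length at least $1$ having $\sigma_j$ or $h_j$ as an endpoint. Then $\av_I\beta_j\le(CE+o(1)M)\theta^j$.
\end{lemma}

The next lemma deals with the slow passage without reference to its length.

\begin{lemma}\label{l:cover}
Let $7\le j\le J+2$. In chart $j$, the density of $B$ is at most $(CE+o(1)M)\theta^j$ in each of the discs
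\[
D(p_j,s),\quad 0<s\le10,\qquad\text{and}\qquad D(a_j,s),\quad e^{-\sigma_j}\le s\le10 .
\]
\end{lemma}

\begin{proof}
We drop the index $j$. The critical point of $F$ escapes from $\Dom F$, so the non-escaping set of $F$ is a hyperbolic Cantor set and has zero area. Hence, for almost every $w$ in the given disc, there is a first $n\geq0$ for which $w'=F^n(w)$ has depth outside $[-3,\sigma+1]$, and $0<|w'|<25$. Let $\delta\geq1$ be the distance from $t(w')$ to $[-2,\sigma]$. Put
\[
R=\min(W,\delta/10),\qquad Q=D(w',R|w'|/\ell).
\]

If $R=W$, then $Q$ is wide. Otherwise $[t(w')-2R,t(w')+2R]$ fills a definite part of an interval which starts at $\sigma$ or ends at $0$. In the latter case, recall that depth $0$ in chart $j$ is depth $h_{j-3}$ in chart $j-3$. So in all cases Lemmas \ref{l:discs} and \ref{l:ends} give $\dens Q\le(CE+o(1)M)\theta^j$.

We claim that the doubled disc $2Q$ pulls back univalently along the orbit of $w$. It lies in $H'$ or in $\{t<-2\}$. The points $p,F(0),\dots,F^{N-1}(0)$ are not in $H'$, by \eqref{e:H}. They are not in $\{t<-2\}$, because their images have modulus less than $3$. So if the claim fails, then $x\in2Q$, $n\geq N$, and $F^{n-N}(w)$ lies in the component of $F^{-N}(2Q)$ which contains $0$. As $2Q$ has diameter $o(1)$, this component lies in $H$. That contradicts the choice of $n$.

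Let $\psi$ be the inverse branch. By \eqref{e:transfer} we get a disc $D(w,\varrho)\subset\psi(Q)$ in which $B$ has density at most $C\dens Q$. This disc does not contain $p$, since $p\notin Q$. If it contains $a$, then $F^n(a)=x$ and $\psi=S|_Q$, so that $\varrho=o(1)e^{-\sigma}$. Hence $\varrho\le s$ in all cases. The lemma follows from the Besicovitch covering theorem.
\end{proof}

\subsection{The first inequality}
Let $10\le j<J$ and $0\le t\le h_j-1$. By \eqref{e:station}, it suffices to show that $\dens Q_t\le(CE+o(1)M)\theta^j$. This is clear if $Q_t$ is wide. Otherwise there are three cases.

(a) If $\nu=0$, apply Lemma \ref{l:cover} at $a_j$.

(b) If $3\le\nu\le k+2$, then $|z_\nu-p_{j+2}|\le C/\ell$, while the radius of $Q_t$ is at least $c/\ell$. Apply Lemma \ref{l:cover} to a disc of comparable radius centered at $p_{j+2}$.

(c) If $\nu\in\{1,k+3,k+4\}$, then $z_\nu\in D(-2,1/100)$ in a chart $i\in\{j,j+1,j+2\}$. By Lemma \ref{l:discs}(1) it is enough to bound $\av_{[t',t'+1]}\beta_{i-3}$ for
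\[
h_{i-3}-0.8\ell\le t'\le h_{i-3}-0.6\ell .
\]
At level $i-3$ we have $t_3=O(L)$ and $h_{i-3}-t_{k+3}=O(L)$, while $h_{i-3}\asymp\ell L$. So these $t'$ have $3\le\nu\le k+2$, and they are covered by the wide case or by case (b).

This proves the first inequality in \eqref{e:two}.

\subsection{The second inequality}
This is where the drift appears. Let $10\le j<J$. In chart $j+2$ put $p=p_{j+2}$ and
\[
\mathcal R=\{W^2/\ell<|w-p|<1/W\},\qquad d\xi=|w-p|^{-2}\,d\mathrm{area}.
\]
Then $\xi(\mathcal R)=(1+o(1))2\pi L$.

Tile the chart by the polar rectangles with depth in $[nW,(n+1)W]$, $n\in\mathbb Z$, and with angular width $2\pi/\ell$. A tile meeting $\mathcal R$ has diameter $O(W/\ell)$, which is $o(1)$ times its distance to $p$. On such a tile, the density of $\xi$ in the coordinates (depth, angle) is constant up to a factor $1+o(1)$. So the $\xi$-proportion of $B$ is at most $(1+o(1))E\theta^{j+2}$ in the tiles inside the unit circle, and at most $(1+o(1))E\theta^{j-1}$ in those outside. Since $|p|=1+O(1/\ell)$, each of these two families has total measure $(\frac12+o(1))\xi(\mathcal R)$. By \eqref{e:theta},
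\begin{equation}\label{e:half}
\xi(B\cap\mathcal R)\le2\pi L\,(0.945+o(1))E\theta^j .
\end{equation}

For $3\le\nu\le k+2$, the map $\Xi=\phi_j^{-1}\circ\psi_\nu$ is univalent on $\Delta$ and vanishes at $z_\nu=p+O(1/\ell)$. On $\mathcal R$ we therefore have
\[
\Xi(w)=(1+o(1))\,\Xi'(z_\nu)(w-p),\qquad \frac{\Xi'(w)}{\Xi(w)}=\frac{1+o(1)}{w-p},
\]
with $|\Xi'(z_\nu)|=e^{-t_\nu}$. Hence $\Xi(\mathcal R)$ contains all the points $u$ with $-\log|u|$ in
\[
I_\nu=[\,t_\nu+\log W+1,\ t_\nu+L-2\log W-1\,],
\]
and $\Xi$ carries $\xi$ to $(1+o(1))|u|^{-2}d\mathrm{area}$. If a point of $B$ in chart $j$ has $\ell$-th power $\Xi(w)$, then $w\in B$. Thus
\[
2\pi\int_{I_\nu}\beta_j\le(1+o(1))\,\xi(B\cap\mathcal R).
\]
By \eqref{e:half}, $\av_{I_\nu}\beta_j\le(0.945+o(1))E\theta^j$.

Let $I\subset[0,h_j]$ have length at least $W=L^2$. The intervals $I_\nu$ are disjoint. Those contained in $I$ cover it, except for a set covered by $O(L)+O(|I|\log W/L)=o(1)|I|$ unit intervals. Hence $\av_I\beta_j\le(0.95E+o(1)M)\theta^j$. This completes the proof of \eqref{e:two} and of Proposition \ref{p:area}. \qed

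\section{Oscillation of the empirical measures}\label{s:stat}

In this section we prove Proposition \ref{p:triple}. From now on $\ell$ is fixed, and $C_\ell$ denotes constants depending only on $\ell$.

\subsection{Choice of the parameter}
Fix $j_0\geq3$ for which the bound in Proposition \ref{p:area} is at most $1/4$. Put $\epsilon_j=2^{-j}/(10n_0)$ and $N_*=\min\mathcal N$. We choose the $N_j$ in Proposition \ref{p:levels} one after the other.

Suppose that $N_0,\dots,N_{j-1}$ are chosen and that $j\geq j_0+9$. For each parameter in $\Lambda'_{j-3}$, at least $3/4$ of $D_{j_0}$ enters $\mathcal D_{j-6}$. The proportion which does so within $n$ steps increases with $n$ and is lower semi-continuous in the parameter. By compactness there is $\tau_j$ such that, for all parameters in $\Lambda'_{j-3}$,
\begin{equation}\label{e:tau}
\text{at least half of $D_{j_0}$ enters $\mathcal D_{j-6}$ within $\tau_j$ steps.}
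\end{equation}
For $j<j_0+9$ put $\tau_j=0$. Choose $N_j\in\mathcal N$ with
\begin{equation}\label{e:N}
\begin{aligned}
N_j&\geq\big(\tau_j+(k+3)n_{j+2}\big)/\epsilon_j &&\text{if }j\equiv0,1\pmod3,\\
N_j&=N_* &&\text{if }j\equiv2\pmod3 .
\end{aligned}
\end{equation}

For $j\geq1$, Lemma \ref{l:fix} gives a point of $\Lambda_j'$ at which $x_i=T_i(\ii p_{i-1})$ for $i=j,j+1,j+2$. There the three critical points land on repelling cycles. By a diagonal argument, along a subsequence the images of these points converge in every $\Lambda'_i$. The limit is our triple $g$. It has all levels $j\geq0$. The points $p_j$ accumulate on its three critical points, so item (4) of Proposition \ref{p:triple} holds.

We will need the following shrinking property.
\begin{itemize}
\item[(S)] If $\psi$ is an inverse branch on $D(0,1/4)$ in chart $j$, then the diameter of $\psi(D(0,1/8))$ in $V$ tends to $0$ as $j\to\infty$, uniformly in $\psi$.
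\end{itemize}
Indeed, $\psi(0)$ lies on the boundary of the non-escaping set of $g$. On discs of a fixed radius centered on this compact set, only boundedly many iterates of $g$ are defined. So no iterate maps such a disc to an arbitrarily small set, and (S) follows from Koebe's theorem.

\subsection{The attractor and its invariant measures}
An \emph{$F_j$-word} is an orbit segment of length $n_j$ which starts in $\Dom F_j$. A \emph{$T_j$-word} is an orbit segment of length $m_j$ which starts in $T_j(\Omega)$. Both are words \emph{of level $j$}. By (L4), words of level $j+3$ are concatenations of shorter ones. In order of time,
\begin{equation}\label{e:words}
F_{j+3}:\ (F_j)^{N_j}\,T_j\,(F_{j+2})^{k}\,T_{j+2}\,T_{j+1},
\qquad
T_{j+3}:\ (F_j)^{N_j}\,T_j\,(F_{j+2})^{k'} .
\end{equation}
Each critical orbit begins with words of arbitrarily high level. Hence, for every $J$, it is a concatenation of words of levels $J$, $J+1$ and $J+2$. By \eqref{e:words}, every word of high level passes close to all three critical points. So the orbit of every point of $A_g$ accumulates on all three, and $A_g$ is minimal.

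Use the Wasserstein distance on probability measures. Let $\mathcal E_j$ be the closed convex hull of the empirical measures of the $F_j$-words. By (S), applied in chart $j-3$, the diameter of $\mathcal E_j$ tends to $0$.

Let $j\equiv i\pmod3$ with $i\in\{0,1\}$. By \eqref{e:times} and \eqref{e:N}, a word of level $j+3$ consists of $F_j$-words, except for a proportion at most $\epsilon_j$ of its length. As $\sum\epsilon_j<\infty$, the empirical measures of all words of level $j\equiv i$ converge to one measure $\mu_i$. It is the limit of $e_{n_j}(c_i)$, so it is invariant and carried by $A_g$.

Let $j\equiv2$. Outside a part of length at most $(N_*+2)n_{j+1}$, a word of level $j+3$ consists of words of level $j+2\equiv1$. These have length at least $N_{j-1}\geq n_{j+1}/\epsilon_{j-1}$. So the empirical measures of the words of level $j\equiv2$ converge to $\mu_1$.

Consequently every sufficiently long segment of a critical orbit has its empirical measure close to $[\mu_0,\mu_1]$. By continuity the same holds for all orbits in $A_g$. The ergodic theorem then shows that $[\mu_0,\mu_1]$ is the set of all invariant probability measures on $A_g$.

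To see that $\mu_0\ne\mu_1$, take a continuous function $\chi:V\to[0,1]$, equal to $1$ on $D(0,1/4)\times\{0\}$ and to $0$ outside $D(0,1/2)\times\{0\}$. For $j\le2$, all the points of a word of level $j$ after the first lie near the unit circles of the sheets. So the average of $\chi$ is $1/n_0$ on $F_0$-words and $0$ on $F_1$-words. Since $\sum\epsilon_j=1/(5n_0)$,
\[
\int\chi\,d\mu_0\geq\frac4{5n_0},\qquad \int\chi\,d\mu_1\le\frac1{5n_0}.
\]
This proves item (1).

\subsection{First entries}
Let $\mathcal S_i=D(0,3)\setminus H_i'$ in chart $i\geq0$. Let $\mathcal S_{-1}$ be the union of the annuli $1/2<|z|<3$ of the three sheets. We claim that
\begin{equation}\label{e:S}
\text{all points of a word of level $j$, except the first, lie in }\textstyle\bigcup_{i<j}\mathcal S_i .
\end{equation}
We have just seen this for $j\le2$. In \eqref{e:words}, consider a subword of level $i$ other than the first. It starts at a point of modulus less than $3$ which has fewer than $N_i$ iterates under $F_i$, or else it starts in $\gamma_i(\Delta)$, where $|w|^\ell\geq1/5$. In both cases it starts in $\mathcal S_i$. So \eqref{e:S} follows by induction.

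The set $\mathcal S_i$ is disjoint from $H_j'$ if $i\le j+2$. If it meets $H_j'$, then it lies in $D(0,1/4)$ in chart $j$. Therefore
\begin{equation}\label{e:free}
\text{the critical orbits avoid the annulus }H_j'\setminus D(0,1/4)\text{ of chart }j.
\end{equation}
In particular every inverse branch on $D(0,1/2)$ in chart $j$ extends univalently to $H_j'$.

\begin{lemma}\label{l:entry}
Let $j\geq12$, and suppose that the orbit of $z$ enters $\mathcal D_{j-6}$ within $\tau$ steps. Then there is an inverse branch $\psi$ of $g^n$, with $n\le\tau+3n_j$, from $D(0,2)$ in chart $j$ to the sheet of $z$, such that $|\psi(0)-z|\le C_\ell|\psi'(0)|$.
\end{lemma}

\begin{proof}
Let $J=j-9$. The set $H_J\cup H_{J+1}\cup H_{J+2}$ contains $\mathcal D_{j-6}$. Let $\tau'\le\tau$ be the first time at which the orbit enters it, and let $w=g^{\tau'}(z)\in H_s$. In chart $s$, let $Q=H_s'$ if $|w|<1/2$. Otherwise let $Q$ be the disc having as a diameter the radial segment through $w$ from radius $1/4$ to $\partial H_s'$.

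We show that $Q$ pulls back univalently to $z$. If $|w|\geq1/2$, this follows from \eqref{e:free}. If $|w|<1/2$, it suffices to pull back $D(0,1/2)$. Suppose that some pullback along the orbit contains a critical point. Let $U$ be the first one, going backward in time, and let $c_i\in U$ with $J\le i\le J+2$.

On the sheet of $c_i$, the map $g$ is a univalent function of the $\ell$-th power $u$ of the coordinate of chart $i$. So the inverse branch onto $g(U)$, extended to $H_s'$, gives a univalent map $\Xi$ from $H_s'$ to the $u$-plane, with $0\in\Xi(D(0,1/2))$. Consider
\[
u^*=\phi_i^{-1}\circ S_i\circ T_i(\ii p_{i-1}).
\]
The set $T_i(\Omega)$ contains $x_i$ and has diameter $O(1/\ell)$, so $|u^*|\le Ce^{-\sigma_i}/\ell$. By \eqref{e:S}, the iterates of a point with $u=u^*$ stay in $\bigcup_{i'\le i}\mathcal S_{i'}$. As $i\le s+2$, they avoid $H_s'$. Hence $u^*\notin\Xi(H_s')$, and Koebe's theorem gives
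\[
\operatorname{diam}\Xi(D(0,1/2))\le C|u^*|<e^{-\sigma_i-1}.
\]
Thus $U\subset H_i$, which contradicts the choice of $\tau'$.

As in the proof of Lemma \ref{l:return}, the $\ell$ maps $R=(\Theta_s\circ\gamma_{s+2}^{k-k'})^{1/\ell}$ are inverse branches from $\Omega$ in chart $s+2$ to chart $s$, with $|R|=\frac12+o(1)$ and $|R'|\asymp1/\ell$. For one of them, $R(\Omega)$ lies in $Q$, within hyperbolic distance $C_\ell$ of $w$. The branches
\[
R,\qquad R\circ T_{s+2},\qquad R\circ T_{s+2}\circ T_{s+1}
\]
are defined on $D(0,1/4)$ in the charts $s+2$, $s+1$ and $s$. They invert at most $3n_j$ iterates, and their derivatives are at least $1/C_\ell$. One of these three discs contains the disc $D(0,2)$ of chart $j$, with ratio of radii at most $C_\ell$. Restrict the corresponding branch to it, and compose with the pullback of $Q$. Koebe's theorem gives the stated estimate.
\end{proof}

By (S), $|\psi'(0)|\to0$ as $j\to\infty$. So $\psi(D(0,1/2))$ fills a proportion at least $1/C_\ell$ of a disc centered at $z$, whose radius tends to $0$.

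\subsection{End of proof of Proposition \ref{p:triple}}
For $i\in\{0,1\}$, let $Y_i$ be the set of points which enter $\mathcal D_{j-6}$ within $\tau_j$ steps for infinitely many $j\equiv i\pmod3$. By \eqref{e:tau}, $Y_i$ contains at least half of $D_{j_0}$. Moreover $Y_i\subset X_g$, because the points of $\mathcal D_J$ have at least $n_J$ iterates and the critical points are recurrent. So $X_g$ has positive area.

Let $Z\subset X_g$ be a completely invariant set of positive area, and let $z\in Z$ be a density point of $Z$. Lemma \ref{l:entry} applies to $z$ for every large $j$. The proportion of $Z$ in $\psi(D_j)$ tends to $1$, and hence so does its proportion in $D_j$. Two disjoint sets cannot both have this property. This proves item (2).

Finally fix $i\in\{0,1\}$, a number $\delta>0$ and an integer $n_*$. Let $Z$ be the set of $z\in Y_i$ such that $e_n(z)$ is at distance at least $\delta$ from $\mu_i$ for all $n\geq n_*$. Take $z\in Z$. For infinitely many $j\equiv i$, Lemma \ref{l:entry} and \eqref{e:N} give a branch $\psi$ of $g^{-n}$ with
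\[
n\le\tau_j+3n_j\le\epsilon_jN_j .
\]
After these $n$ steps, each point of $\psi(D(0,1/2))$ runs through $N_j$ consecutive $F_j$-words, by \eqref{e:H}. Its empirical measure at time $n+N_jn_j$ therefore tends to $\mu_i$, uniformly as $j\to\infty$. So $\psi(D(0,1/2))$ is disjoint from $Z$ for all large such $j$, and $z$ is not a density point of $Z$. Hence $Z$ has zero area.

It follows that $\mu_i$ is an accumulation point of $(e_n(z))_n$ for almost every $z\in Y_i$. This property is completely invariant, so by ergodicity it holds almost everywhere in $X_g$. This proves item (3), and completes the proof of Proposition \ref{p:triple} and of the Main Theorem. \qed

\end{document}
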